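\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathcal{N}_\alpha}
\newcommand{\Nt}{\widetilde{\mathcal{N}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mtr}{\mathcal{M}^{\mathrm{tr}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\len}{\operatorname{length}}

\title{Goldman systems and tropical curves}
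\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the K\"ahler distance on the moduli space of parabolic bundles
is computed by Goldman's functions of the short geodesics,
with an error which is bounded over the whole moduli space of curves.
When the curve degenerates, the moduli space of bundles collapses
along the Goldman system to a convex polytope.
If the rank is large, the resulting measured Gromov--Hausdorff boundary
is the moduli space of tropical curves.
\end{abstract}

\section{Introduction}

Let $G$ be a compact, simply connected, simple Lie group with alcove $A$,
and let $\Sigma$ be a closed oriented surface of genus $g$
with $n$ marked points, where $2g-2+n>0$.
We write $\N$ for the moduli space of flat $G$-connections on $\Sigma$
with prescribed conjugacy classes $\alpha$ of holonomies around the marked points.
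A twist by a central element $c \in G$ is allowed.
A complex structure $X$ on $\Sigma$ identifies $\N$
with a moduli space of parabolic bundles,
and equips it with the $L^2$ K\"ahler metric $g_X$
of Narasimhan \cite{Nar} and Atiyah and Bott \cite{AB}.
The K\"ahler form of $g_X$ is independent of $X$,
but the associated distance $d_X$ is not.

A system $(C_e)_{e \in E}$ of disjoint simple closed curves on $\Sigma$
is described by its dual graph $\Gamma$,
whose vertices are labeled by genera.
The conjugacy classes of the holonomies along these curves give a map
\[
 \Theta_\Gamma = (\vartheta_{C_e})_{e \in E} : \N \longrightarrow A^E ,
\]
which we call the \emph{Goldman system} \cite{Gol}.
Its image is a convex polytope $\Delta_\Gamma(\alpha)$.
For $G = SU(2)$ and a pair-of-pants decomposition,
it is the completely integrable system studied by Jeffrey and Weitsman
\cite{JW1,JW2}.

The Goldman system behaves like a toric moment map,
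but its flows are not holomorphic,
and it is natural to ask how it is seen by the K\"ahler geometry of $\N$.
Nohara and Ueda \cite{NU} treated the case of genus zero, rank two, and small weights.
They identified $\Theta_\Gamma$ with the bending system on a polygon space,
and deduced that it has a toric degeneration.
Algebraic and symplectic degenerations associated with $\Gamma$
are constructed in \cite{Man,BH},
and limits of the K\"ahler polarizations for $SU(2)$
are studied by Andersen \cite{And}.
In mirror symmetry, one expects a Lagrangian torus fibration to appear
as the map along which a degenerating K\"ahler metric collapses \cite{KS}.
We prove that the Goldman system arises in this way,
for every group, genus, and weight.

Give the punctured surface $X$ its complete hyperbolic metric.
A primitive closed geodesic is \emph{short}
if its length is less than $2 \sinh^{-1} 1$.
Short geodesics are simple and mutually disjoint.
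We set
\[
 m_C(X) = \frac{\pi}{\len_X(C)}, \qquad
 M(X) = \sum_{C \text{ short}} m_C(X).
\]
Our main theorem is a formula for the distance.

\begin{theorem} \label{th:main}
There is a constant $K$, depending only on $G$, $g$, and $n$, such that
\[
 \biggl|\, d_X(x,y) - \Bigl( \sum_{C \text{ short}}
   m_C(X) \, |\vartheta_C(x) - \vartheta_C(y)|^2 \Bigr)^{1/2} \biggr| \le K
\]
for every complex structure $X$, every weight $\alpha$, and all $x, y \in \N$.
\end{theorem}

The space $\N$ may be singular here.
A \emph{tropical curve} $(\Gamma, \ell)$ is the dual graph of a non-empty
system of curves, together with lengths $\ell_e > 0$ satisfying $\sum_e \ell_e = 1$.
Their isomorphism classes form a compact space $\Mtr_{g,n}$,
in which an edge is contracted when its length tends to zero.
A sequence $X_j$ in the moduli space $\M_{g,n}$ of curves
\emph{converges to} $(\Gamma,\ell)$ if $M(X_j) \to \infty$ and,
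for suitable markings, $m_{C_e}(X_j)/M(X_j) \to \ell_e$ for all $e \in E$.
This is the convergence in the hybrid compactification
$\M_{g,n} \sqcup \Mtr_{g,n}$ (cf.~\cite{BJ,Od2}).
Any sequence leaving all compact sets has a convergent subsequence.
Let $d_\ell$ be the Euclidean distance on $A^E$
defined by $\sum_e \ell_e |da_e|^2$.

\begin{corollary} \label{cor:collapse}
If $X_j$ converges to $(\Gamma, \ell)$, then
$(\N, M(X_j)^{-1/2} d_{X_j})$ converges to $(\Delta_\Gamma(\alpha), d_\ell)$
in the Gromov--Hausdorff sense,
and the Goldman system $\Theta_\Gamma$ is an $o(1)$-isometry.
If $\N$ is smooth, then the convergence holds in the measured sense.
The limit measure is $\mu_\Gamma = (\Theta_\Gamma)_* \mu$,
where $\mu$ is the Liouville measure of total mass one.
\end{corollary}

The abelian counterpart of Corollary \ref{cor:collapse} is due to Odaka \cite{Od2},
who showed that degenerating abelian varieties collapse to flat tori.
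For Jacobians, the limit loses information:
a tropical Jacobian does not determine the tropical curve \cite{CV}.
The hyperbolic metrics of the curves themselves collapse to metric graphs,
but only finitely many of these graphs occur along holomorphic families \cite{Od1,Od2}.
Non-abelian moduli spaces recover the hybrid boundary exactly.

\begin{theorem} \label{th:Torelli}
For each $g \ge 2$, there is an integer $r_0$ with the following property.
Let $n = 0$, $G = SU(r)$ with $r \ge r_0$, and $c = e^{2\pi\sqrt{-1}/r}$.
Then a tropical curve $(\Gamma,\ell)$ of genus $g$ is determined by
the metric measure space $(\Delta_\Gamma(\alpha), d_\ell, \mu_\Gamma)$,
even if the distance is known only up to scale.
The space of measured Gromov--Hausdorff limits of
$(\N, d_X/\diam d_X, \mu)$, as $X$ tends to infinity in $\M_g$,
is homeomorphic to $\Mtr_g$.
\end{theorem}

The space $\N$ in Theorem \ref{th:Torelli} is the moduli space of stable bundles
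of rank $r$ with a fixed determinant of degree $\pm 1$.
The closest earlier result is the combinatorial Torelli theorem of
Belmans, Galkin, and Mukhopadhyay \cite{BGM},
which recovers a trivalent graph from its polytope for $SU(2)$.
Theorem \ref{th:Torelli} uses no lattice or affine coordinates,
covers all stable graphs, and recovers the lengths and the genera as well.
We do not know whether it holds for small $r$.

For maximal degenerations in rank two, we obtain finer information,
which is parallel to the picture for toric varieties in \cite{BFMN}.

\begin{theorem} \label{th:semiflat}
Let $G = SU(2)$, and suppose that $X_j$ converges to $(\Gamma,\ell)$,
where $\Gamma$ comes from a pair-of-pants decomposition.
Assume that $\N$ is smooth and $\Delta_\Gamma(\alpha)$ has non-empty interior.
\begin{enumerate}
\item
Let $(\vartheta_e, \psi_e)_{e \in E}$ be action-angle coordinates
of the Goldman system.
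For suitable markings, one has
\[
 g_{X_j} = \Bigl( 1 + O \bigl( M(X_j)^{-1} \bigr) \Bigr)
  \sum_{e \in E} \Bigl( m_{C_e}(X_j) \, d\vartheta_e^2
   + \frac{d\psi_e^2}{m_{C_e}(X_j)} \Bigr)
\]
as quadratic forms, uniformly on compact subsets of
$\Theta_\Gamma^{-1}(\Int \Delta_\Gamma(\alpha))$.
\item
For each $k$, the $k$-th eigenvalue of the Laplacian of $(\N, g_{X_j}/M(X_j))$
converges to the $k$-th Neumann eigenvalue of
$(\Delta_\Gamma(\alpha), d_\ell)$.
\end{enumerate}
\end{theorem}

The assumptions hold if $n = 0$ and $c = -1$,
and also if $\alpha$ is generic and $\N$ is non-empty.

The rest of the paper is arranged in the following way.
In Section \ref{sc:metric}, we describe $g_X$ by a variational problem.
In Section \ref{sc:necks}, we recall a uniform model for Riemann surfaces.
In Section \ref{sc:lift}, we lift segments in the Goldman polytope
to paths of bounded length in an extended moduli space.
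This step replaces all analysis near the singular fibers.
In Section \ref{sc:distance}, we prove Theorem \ref{th:main} and Corollary \ref{cor:collapse}.
In Section \ref{sc:semiflat}, we prove Theorem \ref{th:semiflat}.
In Section \ref{sc:measure}, we study the measure $\mu_\Gamma$ by its character expansion.
The lengths of the edges are recovered from it in Section \ref{sc:lengths},
and the graph in Section \ref{sc:graph}, which proves Theorem \ref{th:Torelli}.

\section{K\"ahler metrics on $\N$} \label{sc:metric}

Fix an invariant inner product on the Lie algebra $\g$ of $G$.
Each $h \in G$ is conjugate to $\exp \vartheta(h)$
for a unique point $\vartheta(h)$ of the closed alcove $A$.
The map $\vartheta : G \to A$ is $1$-Lipschitz,
since it identifies $A$ with the metric quotient of $G$ by conjugation.

Let $z_1, \dots, z_n$ be the marked points, and let $z_0$ be one more point of $\Sigma$.
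A weight is an element $\alpha = (\alpha_0, \dots, \alpha_n) \in A^{n+1}$
such that $c = \exp \alpha_0$ is central.
Let $C_i$ be a small loop around $z_i$, and set
\[
 R_\alpha = \{ \rho \in \Hom(\pi_1(\Sigma \setminus \{z_0, \dots, z_n\}), G)
  \mid \vartheta(\rho(C_i)) = \alpha_i, \ 0 \le i \le n \}.
\]
Then $\N = R_\alpha / G$, which we assume to be non-empty.
We say that $\N$ is \emph{smooth} if every stabilizer is the center of $G$.
Goldman's function of an oriented curve $C$ is
$\vartheta_C(\rho) = \vartheta(\rho(C))$.

Let $\rho_t$ be a path in $R_\alpha$ which is differentiable at $t$,
and put $\rho = \rho_t$ and $u = \dot\rho \rho^{-1}$.
The fundamental group acts on $\g$ by the affine isometries
\[
 \gamma \cdot \xi = \Ad_{\rho(\gamma)} \xi + u(\gamma).
\]
The loop $C_0$ acts trivially, so we obtain a flat affine bundle $\mathbb{A}_u$
on $\Sigma^\circ = \Sigma \setminus \{ z_1, \dots, z_n \}$,
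modeled on the flat vector bundle $\g_\rho$.
As $F$ runs over the sections of $\mathbb{A}_u$,
the derivative $dF$ runs over the closed $\g_\rho$-valued one-forms
representing the class of the cocycle $u$.
For a complex structure $X$ on $\Sigma$, we define
\begin{equation} \label{eq:norm}
 \| u \|_X^2 = \inf_F \int_{\Sigma^\circ} \langle dF \wedge * dF \rangle ,
\end{equation}
where $F$ is locally Lipschitz.
The integral is the Dirichlet energy of $F$, and is conformally invariant.
At an irreducible representation, the infimum is attained by
the square-integrable harmonic representative,
and \eqref{eq:norm} is the metric $g_X$ (see e.g.~\cite{TZ}).
Its K\"ahler form $\omega$ is the cup product
$\int \langle \, \cdot \wedge \cdot \, \rangle$.

For $x, y \in \N$, let $d_X(x,y)$ be the infimum of $\int \| u_t \|_X \, dt$
over Lipschitz paths in $R_\alpha$ from a representative of $x$ to one of $y$.
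This is the Riemannian distance if $\N$ is smooth.
In general, we only use that it is a pseudo-distance.

The position of $z_0$ plays no role.
Moving it identifies the moduli spaces without changing the adjoint representations,
and hence without changing $d_X$.
Moving $z_0$ across $C$, or reversing $C$,
composes $\vartheta_C$ with an isometry of $A$.
In particular, $|\vartheta_C(x) - \vartheta_C(y)|$ depends only on
the unoriented isotopy class of $C$ in $\Sigma^\circ$.

\section{Riemann surfaces with long necks} \label{sc:necks}

A \emph{system of curves} $\C = (C_e)_{e \in E}$ consists of disjoint,
essential, non-peripheral simple closed curves in $\Sigma^\circ$,
no two of which are isotopic. In this section it may be empty.
There are finitely many topological types of such systems,
and we fix one representative of each.

Let $S$ be the compact surface obtained from $\Sigma$
by removing open annuli around the curves $C_e$ and open disks around $z_1, \dots, z_n$.
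We place $z_0$ in the interior of $S$,
and fix cylindrical coordinates on a collar of $\partial S$.
Let $J$ be a complex structure on $S$ which is standard on this collar,
and let $m \in [1,\infty)^E$.
By gluing the flat cylinders
\[
 Z_e = [0, m_e] \times \R/\Z \quad (e \in E), \qquad
 Z_i = [0, \infty) \times \R/\Z \quad (1 \le i \le n)
\]
to $(S,J)$, we obtain a marked Riemann surface $X(J,m)$.
The coordinates on these cylinders will be denoted by $(s,\tau)$.

\begin{lemma} \label{lm:model}
There are a constant $K_0$ and a compact set $\J_\C$ of complex structures
for each type $\C$, with the following property.
Every $X \in \M_{g,n}$ is isomorphic to $X(J,m)$ for some $\C$, $J \in \J_\C$, and $m$,
in such a way that $|m_e - m_{C_e}(X)| \le K_0$ for all $e \in E$,
and $m_C(X) \le K_0$ for every simple closed geodesic $C$ not isotopic to any $C_e$.
\end{lemma}

\begin{proof}
We use plumbing coordinates around a point of the Deligne--Mumford compactification.
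A nearby curve is obtained by deforming the complex structure
away from the nodes and the marked points,
and replacing the $e$-th node by $zw = t_e$.
Take $S$ to be the complement of small coordinate disks of radius $\delta$.
The remaining necks are flat cylinders of moduli
$m_e = (2\pi)^{-1} \log (\delta^2/|t_e|)$.
They are glued with the rotations $\arg t_e \in [0, 2\pi)$,
which can be absorbed in $J$ by a bounded shear near $\partial S$.
Hence $J$ stays in a compact set on a small neighborhood of the given point.

The hyperbolic metric extends continuously to the nodal curves away from the nodes,
and the geodesic around the $e$-th neck has length
\[
 \frac{2\pi^2}{\log(1/|t_e|)} + O \Bigl( \frac{1}{\log^2 (1/|t_e|)} \Bigr);
\]
see \cite{Wol}.
This gives the first inequality.
The lengths of all other simple closed geodesics are bounded from below
on the neighborhood, which gives the second.
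Finitely many such neighborhoods cover the compactification.
\end{proof}

Since the position of $z_0$ is irrelevant, we may enlarge $\J_\C$
so that the lemma remains true after relabeling the curves
by any automorphism of the dual graph.

\section{Lifting segments to extended moduli spaces} \label{sc:lift}

Fix a system of curves $\C$, and put $\overline{E} = E \sqcup \{0, \dots, n\}$.
Choose an orientation and a base point on $C_e$ for each $e \in \overline{E}$.
Let $\Pi$ be the fundamental groupoid of $\Sigma \setminus \{z_0, \dots, z_n\}$
with these base points.
As in \cite{HJ}, we consider the extended moduli space
\[
 \Nt = \{ (\rho, a) \in \Hom(\Pi, G) \times A^{\overline{E}} \mid
  \rho(C_e) = \exp a_e \text{ for all } e \in \overline{E} \},
\]
and write $a : \Nt \to A^{\overline{E}}$ for the projection.
Finitely many generators of $\Pi$ embed $\Nt$ in a Euclidean space
as a compact subanalytic set.
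Lengths and speeds of paths in $\Nt$ refer to this embedding.

Let $\Nt_\alpha$ be the subset where $a_i = \alpha_i$ for $0 \le i \le n$.
Restriction to one base point gives a map $\Nt_\alpha \to R_\alpha$.
The composite $\Nt_\alpha \to \N$ is surjective,
because we can conjugate independently at each base point.
It pulls back $\vartheta_{C_e}$ to $a_e$.

\begin{lemma} \label{lm:convex}
The image $P = a(\Nt)$ is a convex polytope, and the fibers of $a$ are connected.
In particular, $\Delta_\Gamma(\alpha)$ is a convex polytope.
\end{lemma}

\begin{proof}
Cut $\Sigma$ along the curves $C_e$ for $e \in \overline{E}$,
and discard the disks around the points $z_i$.
Let $\Sigma_v$ be one of the pieces, of genus $w_v$ with $b_v \ge 1$ boundary components.
The space $Y_v \cong G^{2(w_v + b_v - 1)}$ of representations of its fundamental groupoid
is a compact connected quasi-Hamiltonian $G^{b_v}$-space.
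Its moment map $\Phi_v$ is given by the boundary holonomies \cite[Section 9]{AMM}.
The convexity theorem of Meinrenken and Woodward
(\cite{MW}, \cite[Theorem 7.2]{AMM})
states that, for such a space with a simply connected group,
the fibers of the moment map are connected,
and its image meets the alcove in a convex polytope.

By the van Kampen theorem, the fiber of $\Nt$ over $a$
is the product over $v$ of the fibers of $\Phi_v$
over the tuples $(\exp(\pm a_e))$, with signs given by the orientations.
Hence it is connected.
The element $\exp(-a_e)$ is conjugate to $\exp(a_e^*)$,
where $a \mapsto a^*$ is a linear involution of $A$.
Therefore $P$ is an intersection of inverse images of convex polytopes under linear maps.
The set $\Delta_\Gamma(\alpha)$ is a slice of $P$.
\end{proof}

\begin{proposition} \label{pr:lift}
There is a constant $L$ such that any two points $p, q \in \Nt$
are joined by a Lipschitz path in $\Nt$ of length at most $L$,
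along which $a$ moves monotonically on the segment from $a(p)$ to $a(q)$.
\end{proposition}

\begin{proof}
We work in the o-minimal structure of globally subanalytic sets,
and refer to \cite{vdD} for its standard properties.
By cell decomposition, a definable family of maps $[0,1] \to \Nt$
has the following property.
For some integer $k$, the interval is divided, for each member of the family,
by at most $k$ points into open intervals
on which all the coordinates are continuous and monotone.
Since $\Nt$ is compact, the resulting arcs have uniformly bounded lengths,
and have limits in $\Nt$ at both ends.

First assume that $a(p) = a(q)$.
By Hardt's triviality theorem, $P$ is a finite union of definable sets
over each of which $a$ is definably trivial.
By Lemma \ref{lm:convex} and the triangulation theorem,
the model fibers are definably homeomorphic to finite connected simplicial complexes.
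Two points of such a complex are joined by a broken line
with a bounded number of segments.
Transporting these broken lines by the trivializations gives
a definable family of continuous paths in the fibers of $a$.
Hence $p$ and $q$ are joined within their fiber
by a path of length at most a constant $L'$.

In general, $P$ contains the segment from $a(p)$ to $a(q)$.
By definable choice, there is a definable map $\sigma(p,q,t) \in \Nt$ with
\[
 a(\sigma(p,q,t)) = (1-t) \, a(p) + t \, a(q), \qquad
 \sigma(p,q,0) = p, \qquad \sigma(p,q,1) = q.
\]
For fixed $p$ and $q$, it consists of boundedly many arcs of bounded length.
At a point of discontinuity, the value and the one-sided limits
lie in the same fiber of $a$,
so they can be joined in that fiber by paths of length at most $L'$.
We insert these paths, and parametrize the result by arc length.
\end{proof}

If $p$ and $q$ lie in $\Nt_\alpha$, then so does the path.
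The constant $L$ does not depend on $\alpha$.

\section{The distance formula} \label{sc:distance}

Let $X = X(J,m)$ with $J \in \J_\C$, and write $\vartheta_e = \vartheta_{C_e}$.

\begin{lemma} \label{lm:lower}
Along a Lipschitz path $\rho_t$ in $R_\alpha$, one has
\[
 \sum_{e \in E} m_e \, \Bigl| \frac{d}{dt} \vartheta_e(\rho_t) \Bigr|^2
  \le \| u_t \|_X^2
\]
for almost every $t$.
\end{lemma}

\begin{proof}
Fix a time $t$ at which $\rho_t$ and all $\vartheta_e(\rho_t)$ are differentiable.
Put $h = \rho_t(C_e)$, and decompose
\[
 u(C_e) = \xi + (\eta - \Ad_h \eta),
\]
where $\xi$ is the orthogonal projection of $u(C_e)$ to $\ker(\Ad_h - 1)$.
Then $\rho_{t+\epsilon}(C_e)$ agrees with
$e^{\epsilon \eta} e^{\epsilon \xi} h e^{-\epsilon \eta}$ up to $o(\epsilon)$.
Since $\vartheta$ is $1$-Lipschitz and invariant under conjugation,
we have $|d\vartheta_e/dt| \le |\xi|$.

A section $F$ of $\mathbb{A}_u$ on $Z_e$ is a $\g$-valued function satisfying
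\[
 F(s, \tau+1) = \Ad_h F(s,\tau) + u(C_e).
\]
Its projection to $\ker(\Ad_h - 1)$ therefore increases by $\xi$ around each circle.
It follows that $|\xi|^2 \le \int_0^1 |\partial_\tau F|^2 d\tau$ for every $s$,
so the energy of $F$ on $Z_e$ is at least $m_e |\xi|^2$.
The cylinders are disjoint, and the lemma follows.
\end{proof}

\begin{lemma} \label{lm:upper}
There is a constant $K_1$, depending only on $G$, $\C$, and $\J_\C$,
with the following property.
Suppose that a path $(\rho_t, a_t)$ in $\Nt_\alpha$
is differentiable at $t$ with speed $v$.
Then $\mathbb{A}_u$ has a section $F$ such that
\[
 dF|_{Z_e} = \dot a_e \, d\tau \quad (e \in E), \qquad
 dF|_{Z_i} = 0 \quad (1 \le i \le n),
\]
and the energy of $F$ on $S$ is at most $K_1^2 v^2$.
In particular,
\[
 \| u \|_X^2 \le \sum_{e \in E} m_e |\dot a_e|^2 + K_1^2 v^2 .
\]
\end{lemma}

\begin{proof}
The cocycle $u = \dot\rho \rho^{-1}$ is defined on $\Pi$,
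so the fiber of $\mathbb{A}_u$ over each base point is identified with $\g$.
We take the base point of $C_e$ on the line $\tau = 0$ of $Z_e$.
The holonomy around $Z_e$ is
\[
 \xi \longmapsto \Ad_{\exp a_e} \xi + \dot a_e ,
\]
and $\dot a_e$ is fixed by $\Ad_{\exp a_e}$.
Hence $F_e(s,\tau) = \tau \, \dot a_e$ is a section
on $Z_e$ and the adjacent collars of $S$.
The same formula gives a flat section near each puncture, since $\dot a_i = 0$.

Complete these collars to a finite open cover of $S$
by adding simply connected sets which are disjoint from $\partial S$.
Join each added set to a base point by a fixed path.
Parallel transport of $0 \in \g$ along this path gives a flat section on that set.
None of the sets and paths depends on $J$, $m$, $\alpha$, or $\rho$.
The difference of two of our local sections at a point has norm at most
$|u(\gamma)| + \mathrm{const} \cdot |\dot a|$,
where $\gamma$ belongs to a fixed finite subset of $\Pi$.
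Since $\gamma$ is a fixed word in the generators,
this is bounded by a constant multiple of $v$.

Glue the local sections by a fixed partition of unity.
The resulting section $F$ equals $F_e$ near the corresponding components of $\partial S$,
and $|dF|$ is bounded by a constant multiple of $v$
with respect to a fixed metric on $S$.
Since $\J_\C$ is compact, the energy on $S$ is bounded as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The statement is invariant under changes of marking,
so we may assume that $X = X(J,m)$ as in Lemma \ref{lm:model}.
Put
\[
 D(x,y) = \Bigl( \sum_{e \in E} m_e |\vartheta_e(x) - \vartheta_e(y)|^2 \Bigr)^{1/2}.
\]
By integrating Lemma \ref{lm:lower}, we obtain $D \le d_X$.

Lift $x$ and $y$ to $\Nt_\alpha$, and join them by the path in Proposition \ref{pr:lift}.
Since $a$ moves monotonically on a segment, Lemma \ref{lm:upper} gives
\[
 d_X(x,y) \le \int \Bigl( \sum_{e \in E} m_e |\dot a_e|^2 \Bigr)^{1/2} dt
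  + K_1 \int v \, dt \le D(x,y) + K_1 L .
\]

By Lemma \ref{lm:model}, each curve has coefficients in $D^2$
and in the sum in Theorem \ref{th:main} which differ by a bounded amount.
There are at most $2(3g-3+n)$ curves involved, and $A$ is bounded.
Hence the two sums differ by a bounded amount, and so do their square roots.
Since there are only finitely many types $\C$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:collapse}]
The short geodesics other than the curves $C_e$ contribute $o(M(X_j))$ to $M(X_j)$.
By Theorem \ref{th:main}, we have
\[
 M(X_j)^{-1/2} d_{X_j}(x,y) \longrightarrow
  d_\ell(\Theta_\Gamma(x), \Theta_\Gamma(y))
\]
uniformly in $x$ and $y$.
The map $\Theta_\Gamma$ is onto $\Delta_\Gamma(\alpha)$, which proves the first assertion.
If $\N$ is smooth, then the normalized Riemannian volume of $g_{X_j}$
is $\mu$ for every $j$, which proves the second.
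\end{proof}

\begin{remark}
Let $n = 0$. Every element of $G$ is a commutator,
so each $\vartheta_C$ is onto $A$.
Hence the diameter of $\N$ is comparable to $\mathrm{sys}(X)^{-1/2}$
when the systole of $X$ is small.
If $\N$ is a smooth Fano manifold, then the Einstein constant of an Einstein metric
with K\"ahler form $\omega$ is positive and independent of $X$.
Myers' theorem then shows that $g_X$ is not Einstein
for $X$ outside a compact subset of $\M_g$.
\end{remark}

\section{Semi-flat metrics and spectra} \label{sc:semiflat}

We work under the assumptions of Theorem \ref{th:semiflat},
and write $\Delta = \Delta_\Gamma(\alpha)$ and $M_j = M(X_j)$.
The inner product $-\frac12 \tr(\xi\eta)$ on $\mathfrak{su}(2)$ identifies
$A$ with $[0,\pi]$, and $\vartheta(h)$ with $\cos^{-1}(\frac12 \tr h)$.

We recall the following facts from \cite{Gol,JW1,JW2}.
The set $\N^\circ = \Theta_\Gamma^{-1}(\Int \Delta)$ has full measure,
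and is a Lagrangian torus bundle over $\Int \Delta$.
The functions $\vartheta_e$ are action variables.
Since the base is convex, there are angle variables $\psi_e$ with
$\omega = \sum_e d\vartheta_e \wedge d\psi_e$,
and $\mu_\Gamma$ is a constant multiple of the Lebesgue measure.
The flow of $\partial/\partial\psi_e$ is the twist along $C_e$.
More precisely, let $\xi_e$ be the flat unit section of $\g_\rho$ on $Z_e$
in the direction of $a_e$.
Then $\partial/\partial\psi_e$ is represented, up to sign,
by the one-form $\xi_e \, ds / m_e$ on $Z_e$, extended by zero.

\begin{proposition} \label{pr:semiflat}
For each compact set $\Omega \subset \N^\circ$, there is a constant $K_\Omega$ such that
\begin{equation} \label{eq:semiflat}
 \sum_{e} \Bigl( m_e \, d\vartheta_e^2 + \frac{d\psi_e^2}{m_e + K_\Omega} \Bigr)
 \le g_X \le
 \sum_{e} \Bigl( (m_e + K_\Omega) \, d\vartheta_e^2 + \frac{d\psi_e^2}{m_e} \Bigr)
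\end{equation}
on $\Omega$, for all $X = X(J,m)$ with $J \in \J_\C$.
\end{proposition}

\begin{proof}
The holonomies along the curves $C_e$ are non-central on $\N^\circ$,
so $\Nt_\alpha \to \N$ has smooth local sections there.
Consider a tangent vector
\[
 u = \sum_e \dot\vartheta_e \frac{\partial}{\partial \vartheta_e}
   + \sum_e \dot\psi_e \frac{\partial}{\partial \psi_e}
\]
at a point of $\Omega$.
The first sum lifts to $\Nt_\alpha$ with speed at most a constant times $|\dot\vartheta|$.
Apply Lemma \ref{lm:upper} to this lift,
and add the forms representing the second sum.
We obtain a closed form representing $u$, which equals
\[
 \xi_e \bigl( \dot\vartheta_e \, d\tau \pm \dot\psi_e \, ds/m_e \bigr)
\]
on $Z_e$, vanishes on the cylinders $Z_i$,
and has energy at most $K_\Omega |\dot\vartheta|^2$ on $S$.
Its energy on $Z_e$ is $m_e \dot\vartheta_e^2 + \dot\psi_e^2/m_e$.
This proves the upper bound.

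Since $g_X$ is compatible with $\omega$, we have
\[
 g_X(u,u) = \sup_{u' \ne 0} \frac{\omega(u,u')^2}{g_X(u',u')} .
\]
Substituting the upper bound for $g_X(u',u')$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:semiflat}]
For large $j$, the system of curves given by Lemma \ref{lm:model} for $X_j$
contains all the curves $C_e$, and hence consists of them.
Thus we may write $X_j = X(J_j, m^j)$ with $J_j \in \J_\C$.
Since $m^j_e = m_{C_e}(X_j) + O(1)$ and $m^j_e/M_j \to \ell_e > 0$,
the first assertion follows from Proposition \ref{pr:semiflat}.

Let $\lambda_0^j \le \lambda_1^j \le \cdots$ be the eigenvalues of
\[
 Q_j(f) = M_j \int_{\N} |df|^2_{g_{X_j}} \, d\mu
\]
on $L^2(\mu)$.
Let $\lambda_0 \le \lambda_1 \le \cdots$ be the eigenvalues of
\[
 Q(\varphi) = \int_\Delta \sum_e \frac{1}{\ell_e}
  \Bigl( \frac{\partial \varphi}{\partial \vartheta_e} \Bigr)^2 d\mu_\Gamma ,
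 \qquad \varphi \in H^1(\Int \Delta).
\]
If $\varphi$ is smooth on $\Delta$, then $\varphi \circ \Theta_\Gamma$ is Lipschitz.
Lemma \ref{lm:lower} gives $g_{X_j} \ge \sum_e m_e^j \, d\vartheta_e^2$
on the whole of $\N^\circ$, so that
$Q_j(\varphi \circ \Theta_\Gamma) \le (1 + o(1)) Q(\varphi)$.
Smooth functions on the convex set $\Delta$ are dense in $H^1(\Int\Delta)$.
The min-max principle therefore gives $\limsup_j \lambda_k^j \le \lambda_k$.

For the opposite inequality, fix $J_0 \in \J_\C$ and put $X_0 = X(J_0, (1,\dots,1))$.
The map $X_0 \to X_j$ which is the identity on $S$
and stretches the cylinders linearly has dilatation $O(M_j)$.
By \eqref{eq:norm}, we have $g_{X_j} \le K_2 M_j \, g_{X_0}$ on all of $\N$
for a constant $K_2$. Hence
\begin{equation} \label{eq:coercive}
 Q_j(f) \ge K_2^{-1} \int_{\N} |df|^2_{g_{X_0}} \, d\mu .
\end{equation}

Pass to a subsequence along which $\lambda_k^j$ tends to its lower limit $\Lambda$,
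and take orthonormal eigenfunctions $f_0^j, \dots, f_k^j$.
By \eqref{eq:coercive} and the Rellich lemma, we may assume that they converge,
weakly in $H^1$ and strongly in $L^2$, to orthonormal functions $f_0, \dots, f_k$.
Let $f^j \to f$ be a linear combination of them with fixed coefficients and unit norm.
The upper bound in \eqref{eq:semiflat} gives
\[
 \int_\Omega \sum_e \biggl(
  \frac{M_j}{m_e^j + K_\Omega} \Bigl( \frac{\partial f^j}{\partial \vartheta_e} \Bigr)^2
  + M_j m_e^j \Bigl( \frac{\partial f^j}{\partial \psi_e} \Bigr)^2 \biggr) d\mu
 \le Q_j(f^j) \le \lambda_k^j
\]
for every compact $\Omega \subset \N^\circ$.
Since $M_j m_e^j \to \infty$, we obtain $\partial f/\partial \psi_e = 0$ on $\N^\circ$.
The fibers are connected, so $f = \varphi \circ \Theta_\Gamma$ for some function $\varphi$.
By weak lower semicontinuity, and by letting $\Omega$ exhaust $\N^\circ$,
we see that $\varphi \in H^1(\Int \Delta)$ and $Q(\varphi) \le \Lambda$.
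This holds for all unit vectors in a space of dimension $k+1$,
so that $\lambda_k \le \Lambda$.
\end{proof}

\section{The measure on the Goldman polytope} \label{sc:measure}

From now on, we assume that $n = 0$, $g \ge 2$, $G = SU(r)$,
$c = e^{2\pi\sqrt{-1}/r}$, and $\log r \ge 4$.
Then $\N$ is smooth.
Let $V$ be the set of vertices of $\Gamma$, and let $v_0$ be the vertex containing $z_0$.
For a vertex of genus $w_v$, put
\[
 \chi_v = 2 w_v - 2 + \operatorname{val}(v) \ge 1 .
\]
We write $\chi(U) = \sum_{v \in U} \chi_v$ for $U \subset V$, so that $\chi(V) = 2g-2$.
The two ends of an oriented edge $e$ will be denoted by $e^+$ and $e^-$.

Let $\widehat{G}$ be the set of irreducible representations of $G$.
For $\lambda \in \widehat{G}$, let $\tr_\lambda$ be its character,
and let $c(\lambda)$ be the scalar by which $c$ acts.
Let $J_\lambda(a)$ be the numerator of the Weyl character formula for $\tr_\lambda(\exp a)$.
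The following estimate uses the argument of Guralnick, Larsen, and Manack \cite{GLM}.

\begin{lemma} \label{lm:dim}
\begin{enumerate}
\item
For fixed $r$, the sum $\sum_\lambda (1 + \|\lambda\|)^2 / \dim \lambda$ is finite,
where $\|\lambda\|$ is the norm of the highest weight.
\item
The sum $\sum_\lambda (\dim \lambda)^{-1/2}$ is bounded independently of $r$.
\item
For each integer $d$, there is an integer $k$ with the following property.
If $r$ is large and $\dim \lambda \le r^d$, then the highest weight of $\lambda$ is
\[
 (\lambda^+_1, \lambda^+_2, \dots, 0, \dots, 0, \dots, -\lambda^-_2, -\lambda^-_1)
\]
for a pair $(\lambda^+, \lambda^-)$ of partitions of total size $|\lambda| \le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_1, \dots, x_{r-1}$ be the coefficients of the highest weight
with respect to the fundamental weights.
The Weyl dimension formula and the concavity of the logarithm give
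\[
 \dim \lambda = \prod_{1 \le i \le j \le r-1}
  \Bigl( 1 + \frac{x_i + \dots + x_j}{j-i+1} \Bigr)
  \ge \prod_{l=1}^{r-1} (1 + x_l)^{s_l}, \qquad
 s_l = \sum_{i \le l \le j} \frac{1}{j-i+1} .
\]
There is at least one interval $[i,j]$ containing $l$ of each size $b \le r-1$,
and there are exactly $b$ of them if $b \le \min(l, r-l)$.
Hence $s_l \ge \log r \ge 4$ and $s_l \ge \min(l, r-l)$.

The first assertion follows from $s_l \ge 4$.
The sum in the second is at most $\prod_l \zeta(s_l/2)$,
which is bounded because $\zeta(t) \le 1 + 3 \cdot 2^{-t}$ for $t \ge 2$.
If $\dim \lambda \le r^d$, then $\prod_l (1+x_l) \le e^d$.
Moreover, $x_l \ne 0$ implies $\dim \lambda \ge \binom{r}{l}$,
and hence $\min(l, r-l) \le d$ for large $r$.
This proves the third assertion.
\end{proof}

The Liouville measure is induced from the smooth positive measure on $R_\alpha$
obtained by conditioning the Haar measure on the defining relation.
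Its character expansion is Witten's formula \cite{Wit} (see also \cite{AMW,Sen}).
It states that the density of $\mu_\Gamma$
with respect to the Lebesgue measure on $A^E$ is
\begin{equation} \label{eq:Witten}
 p(a) = \mathrm{const} \cdot \sum_{\lambda : V \to \widehat{G}} c(\lambda_{v_0})
  \prod_{v \in V} (\dim \lambda_v)^{-\chi_v}
  \prod_{e \in E} J_{\lambda_{e^+}}(a_e) \, \overline{J_{\lambda_{e^-}}(a_e)} .
\end{equation}
The series converges in $C^2(A^E)$ by Lemma \ref{lm:dim}(1).
Since $J_\lambda$ vanishes on $\partial A$,
both $p$ and $dp$ vanish on the boundary of $A^E$.
The support of $p$ is $\Delta_\Gamma(\alpha)$, which therefore has non-empty interior.

For $\nu : E \to \widehat{G}$, consider the expectation
\[
 W_r(\nu) = \int \prod_{e \in E} \tr_{\nu_e}(\exp a_e) \, d\mu_\Gamma(a).
\]
By \eqref{eq:Witten} and the orthogonality of characters, we have
\begin{equation} \label{eq:Wilson}
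 W_r(\nu) = \frac{1}{Z_r} \sum_{\lambda : V \to \widehat{G}} c(\lambda_{v_0})
  \prod_{v \in V} (\dim \lambda_v)^{-\chi_v}
  \prod_{e \in E} [\lambda_{e^+} \otimes \nu_e : \lambda_{e^-}],
\end{equation}
where the brackets are multiplicities, and $Z_r$ is the same sum for the trivial $\nu$.

We only use those $\nu$ whose values are the trivial representation,
the standard representation $\square$, its dual $\square^*$, or the adjoint representation.
For fixed pairs of partitions and large $r$,
the multiplicities in \eqref{eq:Wilson} are independent of $r$ \cite{Koi},
and $\dim \lambda$ is asymptotic to a positive multiple of $r^{|\lambda|}$.
Call a labeling of $V$ by pairs of partitions \emph{admissible}
if all these multiplicities are non-zero, and put
\[
 \kappa(\nu) = \min \Bigl\{ \sum_{v \in V} \chi_v |\lambda_v| \Bigm|
  \lambda \text{ is admissible} \Bigr\} \in \Z_{\ge 0} \cup \{ \infty \}.
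\]
The next lemma is the leading term of an expansion
of the type introduced by Gross and Taylor \cite{GT}.

\begin{lemma} \label{lm:order}
If $\kappa(\nu) < \infty$, then $r^{\kappa(\nu)} W_r(\nu)$
has a positive limit as $r \to \infty$.
Otherwise $W_r(\nu)$ decays faster than any power of $r$.
\end{lemma}

\begin{proof}
Each multiplicity in \eqref{eq:Wilson} is at most $\dim \nu_e \le r^2$.
By Lemma \ref{lm:dim}(2), the terms with $\dim \lambda_v > r^d$ for some $v$
have absolute values whose sum is $O(r^{2|E| - d/2})$.
By Lemma \ref{lm:dim}(3), the other terms come from a fixed finite set
of labelings by pairs of partitions.
For each such labeling, we have $c(\lambda_{v_0}) \to 1$.
Hence its term vanishes if it is not admissible,
and is otherwise asymptotic to a positive multiple of $r^{-\sum_v \chi_v |\lambda_v|}$.
There is thus no cancellation among the leading terms.
The same argument shows that $Z_r \to 1$.
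Since $d$ is arbitrary, the lemma follows.
\end{proof}

\section{Recovering the lengths} \label{sc:lengths}

Extend $p$ by zero to the Euclidean space containing $A^E$.
Call a hyperplane \emph{singular} if it has a non-empty relatively open subset
consisting of points near which $p$ is not of class $C^2$.

\begin{lemma} \label{lm:singular}
The singular hyperplanes are exactly the hyperplanes spanned by the facets of $A^E$.
\end{lemma}

\begin{proof}
The function $p$ is $C^2$ away from the boundary of $A^E$,
so there are no other singular hyperplanes.
Fix an edge $e$ and a wall $H$ of $A$.
It suffices to show that the second normal derivative of $p|_{A^E}$
does not vanish identically on the facet $\{ a_e \in H \}$.
Integrating over the other variables, we see that it is enough to prove the following:
near a general point $b \in H$, the density of $(\vartheta_{C_e})_* \mu$
is at least a positive multiple of $\operatorname{dist}(a_e, H)^2$.

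By the Weyl integration formula, this holds if the holonomy along $C_e$,
as a map from the space of representations to $G$,
is a submersion at some point over $h = \exp b$.
Cut $\Sigma$ along the single curve $C_e$, and remove a disk around $z_0$.
The moment map of each piece is a submersion at irreducible representations
\cite[Proposition 4.1]{AMM}.
Hence it suffices to find an irreducible representation on each piece,
with boundary holonomies $h^{\pm 1}$ and $c$.

Every piece has positive genus.
We take all boundary holonomies to be diagonal, and all handles but one to be trivial.
We then need an irreducible pair $(x,y)$
whose commutator is a given diagonal matrix $t \in G$.
If $C_e$ is non-separating, then $t = c^{\pm 1}$.
If it is separating, then $t$ is a scalar multiple of $h^{\pm 1}$,
and has a simple eigenvalue because $b$ is general.

Let $y$ be a scalar multiple of the cyclic permutation matrix,
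and let $x$ be diagonal with $x_i/x_{i+1} = t_i$.
This is possible since $\det t = 1$,
and the scalars can be chosen so that $x, y \in G$.
A matrix commuting with $y$ is a polynomial in $y$.
Hence $(x,y)$ is irreducible unless the sequence $(x_i)$
is invariant under a non-trivial cyclic shift.
If $t = c^{\pm 1}$, then the $x_i$ are distinct.
If $t$ has a simple eigenvalue, then $(t_i)$ has no such invariance,
and neither does $(x_i)$.
\end{proof}

\begin{proposition} \label{pr:lengths}
Suppose that the metric measure spaces of two tropical curves
$(\Gamma,\ell)$ and $(\Gamma',\ell')$ are isomorphic up to scale.
Then there is a bijection $E \cong E'$ preserving the lengths, such that
\[
 |W_r(\nu)| = |W'_r(\nu')|
\]
for all $\nu$, where $\nu'$ is obtained by dualizing $\nu$ on a fixed subset of the edges.
\end{proposition}

\begin{proof}
A similarity between convex bodies extends to an affine similarity
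of the ambient Euclidean spaces.
It takes $p$ to a constant multiple of $p'$,
and hence preserves the singular hyperplanes.
By Lemma \ref{lm:singular}, the interior of $A^E$ is the unique component
of the complement of these hyperplanes on which $p$ is not identically zero.
Therefore the similarity maps $A^E$ onto $A^{E'}$.

Join two facets of $A^E$ if they are not orthogonal.
The components of the resulting graph are affine Dynkin diagrams of type $A_{r-1}$,
one for each edge of $\Gamma$.
Hence the similarity is a product of similarities between the factors,
and it defines a bijection $E \cong E'$.
The factor of $e$ is the alcove scaled by $\sqrt{\ell_e}$.
Thus $\ell'$ is proportional to $\ell$, and they are equal because both have sum one.

On each factor we are left with an isometry of $A$.
The isometry group of $A$ is the automorphism group of the affine Dynkin diagram.
It is generated by the maps induced by $h \mapsto ch$ and $h \mapsto h^{-1}$.
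The former multiplies each irreducible character by a root of unity,
and the latter replaces it with the dual character.
\end{proof}

\section{Recovering the graph} \label{sc:graph}

For disjoint subsets $B, T \subset E$, let $\kappa(B,T)$ be the minimum of $\kappa(\nu)$
over all $\nu$ which are $\square$ or $\square^*$ on $B$,
adjoint on $T$, and trivial elsewhere.
For $U \subset V$, let $i_U(e) \in \{0,1,2\}$ be the number of ends of $e$ in $U$,
and put
\[
 \partial U = \{ e \mid i_U(e) = 1 \}, \qquad
 E(U) = \{ e \mid i_U(e) = 2 \}.
\]
A set of the form $\partial U$ is called a \emph{cut}.
Since $\Gamma$ is connected, it determines the pair $\{ U, V \setminus U \}$.

\begin{lemma} \label{lm:cuts}
The function $\kappa(B,T)$ determines the set of cuts.
For each non-empty cut $\partial U$, it also determines the unordered pair
\[
 \bigl\{ (i_U, \chi(U)), \ (i_{V \setminus U}, \chi(V \setminus U)) \bigr\}.
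\]
\end{lemma}

\begin{proof}
Let $\lambda$ be an admissible labeling for one of the $\nu$ defining $\kappa(B,T)$.
The parity of $|\lambda_v|$ changes across the edges in $B$, and across no other edge.
Hence $B = \partial U$ for $U = \{ v \mid |\lambda_v| \text{ is odd} \}$, and
\[
 \sum_{v \in V} \chi_v |\lambda_v| \ge \chi(U).
\]
If equality holds, then $\lambda$ is trivial outside $U$.
This forces $T \subset E(U)$,
since the adjoint representation does not contain the trivial one.
Conversely, suppose that $B = \partial U$ and $T \subset E(U)$.
Then the labeling by $\square$ on $U$ and by the trivial representation elsewhere
is admissible for a suitable choice of $\nu$ on $B$, and attains equality.

It follows that $B$ is a cut if and only if $\kappa(B,\emptyset) < \infty$.
In this case $\kappa(B,\emptyset)$ is the smaller of the values of $\chi$ on its two sides.
Moreover, $\kappa(B,T) = \kappa(B,\emptyset)$ if and only if
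$T \subset E(U)$ for a side $U$ with $\chi(U) = \kappa(B,\emptyset)$.
A maximal such $T$ is therefore equal to $E(U)$ for such a side, and gives $i_U$.
The other side is given by $i_{V \setminus U} = 2 - i_U$ and
$\chi(V \setminus U) = 2g - 2 - \chi(U)$.
\end{proof}

\begin{proposition} \label{pr:graph}
Let $\Gamma$ and $\Gamma'$ be dual graphs of genus $g$.
A bijection $E \cong E'$ which preserves $\kappa(B,T)$
is induced by an isomorphism $\Gamma \cong \Gamma'$ preserving the genera of the vertices.
\end{proposition}

\begin{proof}
We need a bijection $V \cong V'$ preserving the data $(i_v, \chi_v)$.
There are $2^{|V|-1}$ cuts, so that $|V| = |V'|$.
If $|V| = 1$, there is nothing to prove.
If $|V| = 2$, the assertion is Lemma \ref{lm:cuts}.
Assume that $|V| \ge 3$.
Then distinct vertices have distinct functions $i_v$, since $\Gamma$ is connected.

Let $v \in V$.
By Lemma \ref{lm:cuts}, some $U' \subset V'$ has the same data as $\{ v \}$.
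Suppose that $U'$ has more than one element.
For each $v' \in U'$, the same lemma gives a subset $U_{v'} \subset V$
with $i_{U_{v'}} = i_{v'}$. We have
\[
 i_v = \sum_{v' \in U'} i_{U_{v'}} ,
\]
and every summand is non-zero.
Hence $v \notin U_{v'}$ for all $v'$.
The displayed equality now shows that every edge at a vertex of some $U_{v'}$
joins it to $v$, and that every edge at $v$ is of this form.
Since $\Gamma$ is connected, every edge of $\Gamma$ joins $v$ to another vertex.
At most one vertex has this property, because $|V| \ge 3$.

Thus all vertices of $\Gamma$, with at most one exception,
have the same data as distinct vertices of $\Gamma'$.
The remaining vertices also have the same data,
since $\sum_v i_v = 2$ and $\sum_v \chi_v = 2g-2$ on both graphs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Torelli}]
For fixed $g$, there are finitely many choices of two graphs $\Gamma$ and $\Gamma'$,
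a bijection of their edges, a set of edges to be dualized,
and a function $\nu$ with values in our four representations.
By Lemma \ref{lm:order}, we can choose $r_0$ such that,
for $r \ge r_0$ and all these choices,
\[
 |W_r(\nu)| = |W'_r(\nu')| \quad \Longrightarrow \quad \kappa(\nu) = \kappa'(\nu').
\]

Suppose that two tropical curves have isomorphic metric measure spaces up to scale.
Proposition \ref{pr:lengths} gives a bijection of the edges preserving the lengths.
It preserves $\kappa(B,T)$,
since dualizing permutes the functions $\nu$ over which the minimum is taken.
By Proposition \ref{pr:graph}, it is an isomorphism of tropical curves.
This proves the first assertion.

Consider the map sending $(\Gamma,\ell) \in \Mtr_g$ to
$(\Delta_\Gamma(\alpha), d_\ell, \mu_\Gamma)$, rescaled to diameter one.
It is continuous on each closed cell of $\Mtr_g$,
because the pseudo-distance $d_\ell(\Theta_\Gamma(x), \Theta_\Gamma(y))$ on $(\N,\mu)$
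depends continuously on $\ell$, uniformly in $x$ and $y$,
also when some of the lengths become zero.
It is injective by the first assertion.
Since $\Mtr_g$ is compact, it is a homeomorphism onto its image.

Every sequence tending to infinity in $\M_g$
has a subsequence converging to a tropical curve.
Conversely, every tropical curve is the limit of the surfaces
with plumbing parameters $t_e = \exp(-j \ell_e)$ as $j \to \infty$.
By Corollary \ref{cor:collapse}, the image of our map
is therefore exactly the space of limits.
\end{proof}

\end{document}
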